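\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\bt}{\mathbf t}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\fp}{f.p.}

\begin{document}

\title[Steady vortex filaments without symmetry]{Desingularization of steady vortex filaments in three-dimensional domains without symmetry}
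\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which closed vortex filaments can be approximated by steady Euler flows in an arbitrary bounded three-dimensional domain with impermeable wall. The answer is given by a Kirchhoff--Routh functional on the space of links. Every limit filament is a critical point of this functional, and one third of the kinetic energy of the approximating flows lies in the motion along the filament. Conversely, every nondegenerate critical point is the limit of piecewise smooth steady flows whose vorticity is a vortex sheet on the boundary of a thin tube. As an application, every smooth bounded domain contains at least three thin steady vortex rings with nonzero circulation. The flows are obtained from an energy of the tube, and no symmetry is assumed.
\end{abstract}

\maketitle

\section{Introduction and main results}
\subsection{Introduction}
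The velocity $u$ and the pressure $P$ of a steady ideal fluid in a container $D\subset\R^3$ satisfy
\begin{equation}\label{euler}
\begin{cases}
(u\cdot\nabla)u=-\nabla P,\quad \dv u=0&\text{in }D,\\
u\cdot\nu=0&\text{on }\partial D,
\end{cases}
\end{equation}
where $\nu$ is the outer normal. Throughout, $D$ is bounded and connected with $C^\infty$ boundary. By a \emph{steady flow} we mean a weak solution $u\in L^2(D;\R^3)$ of \eqref{euler}. That is, $\int_Du\cdot\nabla\phi=0$ for all $\phi\in C^\infty(\overline D)$, and
\begin{equation}\label{weak}
\int_D u\otimes u:\nabla\zeta\,dx=0\qquad\text{for all }\zeta\in C_c^\infty(D;\R^3)\text{ with }\dv\zeta=0 .
\end{equation}

We are interested in flows whose vorticity $\curl u$ concentrates on curves. A \emph{link} $\gamma$ is a union of disjoint smooth oriented embedded closed curves $\gamma_1,\dots,\gamma_N\subset D$. We write $L_i$ for their lengths and $\bt$ for the unit tangent. Fix numbers $\Gamma_i\ne0$. Fix also a smooth field $U$ on $\overline D$ that is divergence free, curl free and tangent to $\partial D$; if $D$ is simply connected, then $U=0$. The velocity field of the filament $\gamma$ with circulations $2\pi\Gamma_i$ is
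\begin{equation}\label{ugamma}
u_\gamma=U+B_\gamma+\nabla H_\gamma,\qquad
B_\gamma(x)=\sum_i\frac{\Gamma_i}{2}\oint_{\gamma_i}\frac{\bt(s)\times(x-\gamma_i(s))}{|x-\gamma_i(s)|^3}\,ds,
\end{equation}
where $\Delta H_\gamma=0$ in $D$ and $\partial_\nu H_\gamma=-B_\gamma\cdot\nu$ on $\partial D$. This field has infinite energy. Removing the divergent part, we define
\begin{equation}\label{Kdef}
\cK(\gamma)=\lim_{\delta\to0}\Big(\frac1{2\pi}\int_{\{x\in D:\ \dist(x,\gamma)>\delta\}}|u_\gamma|^2dx-\sum_i\Gamma_i^2L_i\ln\frac1\delta\Big).
\end{equation}
In the plane, the same procedure gives the Kirchhoff--Routh function of point vortices \cite{Lin}.

\begin{definition}
A link $\gamma$ is an \emph{equilibrium} if, for some real numbers $M_1,\dots,M_N$, it is a critical point of the Kirchhoff--Routh functional
\[
\cW=\cK+\sum_i\Gamma_i^2M_iL_i .
\]
It is \emph{nondegenerate} if the Hessian of $\cW$ at $\gamma$, acting on smooth normal fields, has trivial kernel.
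\end{definition}

The desingularization problem asks for steady flows close to $u_\gamma$. In planar domains it is well understood: nondegenerate critical points of the Kirchhoff--Routh function generate concentrated steady vortices, and every bounded domain contains such a vortex. See \cite{Tu,SV,CLW,CPY}, and \cite{CQZ} for cores bounded by vortex sheets.

In three dimensions the known constructions use a symmetry that reduces \eqref{euler} to a planar problem. Vortex rings are treated in \cite{FB,DV}, and ring-shaped vortex sheets in \cite{MS}. Rotating helical filaments are constructed in \cite{DDMW,CW2,QW,AMY}. The starting point of the present work is the paper of Cao and Wan \cite{CW1}, who obtained steady helical filaments in every helical domain with smooth, bounded, simply connected cross-section. For general curves, Jerrard and Seis \cite{JS} derived the binormal flow from the time-dependent equations, assuming that the vorticity stays concentrated.

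Steady flows without symmetry are known in other regimes. These include Beltrami fields with knotted vortex tubes \cite{EP}, piecewise smooth equilibria in toroidal domains \cite{BL,ELP}, and the recent flows with nested tori in \cite{EPP,NWW}. None of them concentrates on a filament in an irrotational fluid. Gavrilov's compactly supported flows \cite{Gav} fit in any container, but they have no circulation around their support. To our knowledge, it was not known whether a general container carries any thin steady vortex with nonzero circulation.

Our aim is to carry the planar theory over to arbitrary three-dimensional domains. We measure the convergence of steady flows $u_j$ to a filament by
\begin{equation}\label{conv}
\int_D\dist(x,\gamma)\,|u_j-u_\gamma|^2dx\to0 .
\end{equation}
The weight makes the energy of $u_\gamma$ finite. Since $1/\dist(\cdot,\gamma)$ is integrable, \eqref{conv} implies $u_j\to u_\gamma$ in $L^1(D)$. Hence $\curl u_j\to\sum_i2\pi\Gamma_i\bt\,\delta_{\gamma_i}$ in the sense of distributions.

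The first theorem gives necessary conditions. It assumes nothing about the regularity or the structure of the vortex core.

\begin{theorem}\label{thm1}
Let $u_j$ be steady flows in $D$ that satisfy \eqref{conv} for a link $\gamma$. Then:
\begin{enumerate}
\item $\gamma$ is an equilibrium.
\item $\int_D|u_j|^2dx\to\infty$, and for every smooth extension $\tilde\bt$ of $\bt$ to $\overline D$,
\[
\int_D(u_j\cdot\tilde\bt)^2dx=\frac13\int_D|u_j|^2dx+O(1).
\]
\end{enumerate}
\end{theorem}

The second theorem is the converse, and it is our main result.

\begin{theorem}\label{thm2}
Let $\gamma\subset D$ be a nondegenerate equilibrium. For every sufficiently small $\ep>0$ there are disjoint smooth solid tori $T_{\ep,1},\dots,T_{\ep,N}\Subset D$ and a steady flow $u_\ep$ with the following properties.
\begin{enumerate}
\item On each side of the surfaces $\partial T_{\ep,i}$, the flow is irrotational, smooth up to the boundary and tangent to it. Its circulation around $T_{\ep,i}$ is $2\pi\Gamma_i$.
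\item $\partial T_{\ep,i}=\{\gamma_i(s)+\xi_i(s)+\ep(1+\rho_i(s,e))e:\ e\perp\bt(s),\ |e|=1\}$, where $\xi_i$ is a normal field and $\|\xi_i\|_{C^2}+\|\rho_i\|_{C^2}\le\ep^{1/20}$.
\item $u_\ep$ satisfies \eqref{conv} as $\ep\to0$, and $\int_{T_{\ep,i}}|u_\ep|^2dx=\pi\Gamma_i^2L_i\ln\frac1\ep+O(1)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The vorticity of $u_\ep$ is a vortex sheet on the boundary of the tubes, and each tube carries a strong axial jet. By Theorem \ref{thm1}(2), strong axial motion cannot be avoided. This agrees with \cite{CW1}, where the helical vortices have no swirl and, for an impermeable wall, are pushed to the boundary. That an axial flow slows down a curved filament is known from formal asymptotics \cite{WB,MoS}. Here the jet cancels the logarithmic part of the self-induced velocity, and the finite, nonlocal part decides the position of the filament.
\end{remark}

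The third theorem has no nondegeneracy assumption. For $x_0\in D$ and a unit vector $n$, let
\[
d(x)=\frac{3(n\cdot(x-x_0))(x-x_0)}{|x-x_0|^5}-\frac{n}{|x-x_0|^3}
\]
be the dipole field. Let $h$ be harmonic in $D$ with $\partial_\nu h=-d\cdot\nu$, and put
\begin{equation}\label{robin}
\cR(x_0,\pm n)=\int_{\R^3\setminus D}|d|^2dx+\int_D|\nabla h|^2dx .
\end{equation}
This function on $D\times\R P^2$ plays the role of the Robin function.

\begin{theorem}\label{thm3}
Let $D$ be any smooth bounded domain, and let $N=1$, $\Gamma_1=1$, $U=0$. There is $R_0>0$ such that the following holds for every $R\in(0,R_0)$.
\begin{enumerate}
\item For all sufficiently small $\ep$ there are at least three steady flows in $D$, with distinct tubes, each satisfying (1)--(3) of Theorem \ref{thm2} with respect to a curve $\gamma^\ep$.
\item The curves $\gamma^\ep$ lie in a compact family of smooth curves, each within distance $O(R^4)$ of a circle of radius $R$. Along a subsequence they converge to an equilibrium $\gamma$, and the flows converge to $u_\gamma$ in $L^1(D)$.
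\item As $\ep\to0$ and then $R\to0$, the centre and the axis of one of these rings approach the set of minimum points of $\cR$.
\end{enumerate}
\end{theorem}

\begin{remark}
Our flows are piecewise smooth, whereas those of \cite{CW1} are $C^1$. We do not know whether Theorems \ref{thm2} and \ref{thm3} hold with bounded vorticity. Filaments that converge to the wall are not treated here.
\end{remark}

We comment briefly on the proofs. We take the tube as the unknown, and we write the continuity of the pressure as the Euler--Lagrange equation of a functional $J_\ep$. The flow runs along the tube on one side of the sheet and around it on the other. The free boundary problem is therefore elliptic and has no small divisors. This is the steady form of the Syrovatskii condition for current-vortex sheets (see \cite{LX}).

The difficulty is uniformity in $\ep$. Under a displacement of the axis, the second variation contains terms of size $\ep^{-2}$ that cancel. We avoid computing them by working with deformations of $D$, for which all derivatives of $J_\ep$ are $O(\ln\frac1\ep)$. For long waves, an expansion of the values of $J_\ep$ then determines its derivatives by interpolation. For short waves we compare with a straight tube, whose dispersion relation is that of the sharp-boundary pinch \cite{Ta}, and the jet makes the Hessian definite. We then correct an approximate solution of high order, as in \cite{MM}. Theorem \ref{thm1} follows by testing \eqref{weak} with fields adapted to the curve, in the spirit of \cite{JS}.

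Section 2 sets up the variational problem. Section 3 studies $J_\ep$ as $\ep\to0$ and solves the equation up to a finite-dimensional error. Section 4 contains the proofs of the three theorems.

\section{Variational problem}

We write the proofs for $N=1$ and $\Gamma_1=1$. For a link, one uses the coordinates below near each component and sums the terms attached to the tubes with weights $\Gamma_i^2$. The components interact only through the exterior flow and the functional $\cK_1$ below, and we never assume that these split. We identify vector fields with $1$-forms and put $\lambda=\ln\frac1\ep$. The letter $C$ denotes constants independent of $\ep$.

\subsection{The Kirchhoff--Routh functional}
Let $s\in\R/L\mathbb Z$ be arclength on $\gamma$, and let $(\bt,e_1,e_2)$ be a smooth positive orthonormal frame. We use the coordinates
\[
x=\gamma(s)+y_1e_1+y_2e_2,\qquad y=re_r,\qquad e_r=(\cos\theta,\sin\theta),\qquad e_\theta=\partial_\theta e_r,
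\]
on a tubular neighbourhood $\{r<5r_0\}\Subset D$. There the Euclidean metric $g$ equals $ds^2+|dy|^2+O(r)$. Splitting off the tangent line in the Biot--Savart integral gives the classical estimate (see \cite{Sa})
\begin{equation}\label{near}
u_\gamma=d\theta+O(\ln\tfrac1r)\qquad\text{as }r\to0 .
\end{equation}

For a regular parametrization $c$ of a curve on $\R/L\mathbb Z$, put
\[
p=c',\qquad \bar p_\sigma(s)=\int_0^1p(s+t\sigma)\,dt,\qquad F(p_1,p_2,p_3)=\frac{p_1\cdot p_2}{|p_3|}.
\]
We write $\fp\int f\frac{d\sigma}{|\sigma|}$ for the limit of $\int_{\delta<|\sigma|<L/2}f\frac{d\sigma}{|\sigma|}+2f(0)\ln\delta$ as $\delta\to0$.

\begin{lemma}\label{le-K}
The limit \eqref{Kdef} exists, with error $O(\delta\ln^2\delta)$. One has $\cK=\sum_i\Gamma_i^2\cK_0(\gamma_i)+\cK_1$, where
\begin{align}
\cK_0(c)&=\oint\Big[\frac12\fp\!\int F\big(p(s),p(s+\sigma),\bar p_\sigma(s)\big)\frac{d\sigma}{|\sigma|}+|p|\ln(2|p|)\Big]ds,\label{K0}\\
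\cK_1(\gamma)&=\sum_{i\ne j}\frac{\Gamma_i\Gamma_j}2\oint\!\!\oint\frac{d\gamma_i\cdot d\gamma_j}{|\gamma_i-\gamma_j|}
-\frac1{2\pi}\int_{\R^3\setminus D}|B_\gamma|^2+\frac1{2\pi}\int_D\big(|U|^2+2U\cdot B_\gamma-|\nabla H_\gamma|^2\big).\label{K1}
\end{align}
\end{lemma}

\begin{proof}
We have $B_\gamma=\curl\mathbf A$ with $\mathbf A=\frac12\oint\bt\,ds/|x-\gamma(s)|$. Let $k(s)$ be the bracket in \eqref{K0} for the arclength parametrization. For $x$ with coordinates $(s,y)$, the difference
\[
\frac{\bt(s)\cdot\bt(s+\sigma)}{|x-\gamma(s+\sigma)|}-\frac1{\sqrt{\sigma^2+r^2}}
\]
is within $O(r/(r+|\sigma|))$ of its value at $r=0$. Hence $\mathbf A\cdot\bt(s)=\ln\frac1r+k(s)+O(r\ln\frac1r)$. Off $\gamma$ we have $|B_\gamma|^2=\dv(\mathbf A\times B_\gamma)$, so \eqref{near} gives
\[
\frac1{2\pi}\int_{\{x\in\R^3:\ \dist(x,\gamma)>\delta\}}|B_\gamma|^2=L\ln\frac1\delta+\oint k\,ds+O(\delta\ln^2\delta).
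\]
Other components add a smooth term to $\mathbf A$, which produces the first sum in \eqref{K1}. The remaining terms follow from $\int_DB_\gamma\cdot\nabla H_\gamma=-\int_D|\nabla H_\gamma|^2$ and $\int_DU\cdot\nabla H_\gamma=0$. Finally, a cut-off $\delta$ in a general parameter is a cut-off $\delta|p|(1+O(\delta))$ in arclength. So \eqref{K0} does not depend on the parametrization.
\end{proof}

Apart from a constant, $\cK_1$ is a sum of single and double line integrals over $\gamma$ with smooth kernels.

For $\xi:\R/L\mathbb Z\to\R^2$ put $\gamma_\xi=\gamma+\xi_1e_1+\xi_2e_2$. Let $\nabla\cW$ be the $L^2$ gradient of $\xi\mapsto\cW(\gamma_\xi)$, and let $\cH$ be its derivative at $\xi=0$. Let $\Theta$ be the Fourier multiplier $\ln(2+|k|)$, where $k\in\frac{2\pi}L\mathbb Z$, and put $H^n_{\ln}=\Theta^{-1}H^n$.

\begin{lemma}\label{le-H}
For every integer $n\ge0$, $\nabla\cW$ is a smooth map from a neighbourhood of $0$ in $H^{n+2}_{\ln}$ to $H^n$, and it depends smoothly on $\gamma$. Moreover,
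\[
\cH=\Theta\partial_s^2+\mathsf R,\qquad \mathsf R:H^{n+2}\to H^n\ \text{ bounded for all }n\in\mathbb Z .
\]
\end{lemma}

\begin{proof}
The gradients of $\cK_1$ and of the length are smooth from $H^{n+2}$ to $H^n$. The gradient of $\cK_0$ with respect to $c$ is $-\partial_s\mathcal G(p)$, where, with $F_j=\partial F/\partial p_j$,
\begin{multline*}
\mathcal G(p)=\nabla_p\big(|p|\ln(2|p|)\big)+\frac12\fp\!\int\Big[F_1\big(p(s),p(s+\sigma),\bar p_\sigma(s)\big)+F_2\big(p(s-\sigma),p(s),\bar p_\sigma(s-\sigma)\big)\\
+\int_0^1F_3\big(p(s-t\sigma),p(s+\sigma-t\sigma),\bar p_\sigma(s-t\sigma)\big)dt\Big]\frac{d\sigma}{|\sigma|}.
\end{multline*}
Each argument is $p(s)$, a translate $p(s+t'\sigma)$ with $|t'|\le1$, or an average of such translates. Expand each $F_j$ to first order at $(p(s),p(s),p(s))$.

The term of order zero is a smooth function of $p(s)$. For small $\sigma$, the remainder is quadratic in the differences $p(s+t'\sigma)-p(s)$. These are bounded in $H^{n+1}$ and are $O(|\sigma|^{1/2})$ in $L^\infty$. So the remainder and its derivatives in $p$ are $O(|\sigma|^{1/2})$ in $H^{n+1}$, which is integrable against $d\sigma/|\sigma|$. For $\sigma$ away from zero there is no singularity, because $c$ is embedded.

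In the terms of first order we use
\[
\int_{|\sigma|<L/2}(e^{ikt'\sigma}-1)\frac{d\sigma}{|\sigma|}=-2\ln(2+|k|)+O\big(1+|\ln|t'||\big).
\]
The error is integrable in the averaging parameters. The coefficients of these terms add up to $\sum_{i,j}F_{ij}-F_{11}-F_{22}$. This equals $D^2|p|$, since $F(p,p,p)=|p|$ and $F_{11}=F_{22}=0$. Therefore
\[
\mathcal G(p)=-\big(D^2|p|\big)\Theta p+\mathcal G_1(p),\qquad \mathcal G_1:H^{n+1}\to H^{n+1}\text{ smooth}.
\]
The commutator of $\Theta$ with a smooth function is bounded on each $H^n$, so the first claim follows. At $p=\bt$ the matrix $D^2|p|$ is the normal projection, so linearization gives the second claim for $n\ge0$. Since $\mathsf R$ is symmetric, duality and interpolation give it for all $n$.
\end{proof}

Let $Z$ be a finite-dimensional space of smooth normal fields. We call $(\gamma,Z)$ \emph{admissible} if $\nabla\cW(\gamma)\in Z$ and no smooth $\xi\ne0$ satisfies $\xi\perp Z$ and $\cH\xi\in Z$. Thus $(\gamma,\{0\})$ is admissible exactly when $\gamma$ is a nondegenerate critical point. For an admissible pair and every $n\in\mathbb Z$,
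\begin{equation}\label{iso}
(H^{n+2}_{\ln}\cap Z^\perp)\times Z\to H^n,\qquad(\xi,z)\mapsto\cH\xi-z\qquad\text{is an isomorphism.}
\end{equation}
Indeed, this map is Fredholm of index zero by Lemma \ref{le-H}. As $n$ grows, its kernel can only shrink and the dimension of its cokernel can only grow. So the kernel is independent of $n$ and consists of smooth fields.

\subsection{The free boundary problem}
Let $T\Subset D$ be a smooth solid torus with core $\gamma'$. Let $u^+$ minimize $\int_{D\setminus T}|w|^2$ among the fields $w=U+B_{\gamma'}+\nabla\phi$. Let $v$ minimize $\int_T|w|^2$ among the curl-free fields in $T$ with circulation one along $\gamma'$. Both minimizers are divergence free and tangent to the boundary of their domains. Put
\[
E(T)=\frac1{2\pi}\int_{D\setminus T}|u^+|^2,\qquad \mathfrak c(T)=\int_T|v|^2,\qquad \ell(T)=\Big(\frac{|T|}{\mathfrak c(T)}\Big)^{1/2}.
\]
For a thin round tube, $\ell$ is close to the length. Our functional is
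\begin{equation}\label{J}
J_\ep(T)=E(T)+\frac{|T|}{2\pi\ep^2}-\Lambda\,\ell(T),\qquad\Lambda=\lambda+\frac12-M .
\end{equation}

\begin{lemma}\label{le-EL}
Put $u^-=(\pi\Lambda\ell/\mathfrak c)^{1/2}v$ and $\beta=\pi\Lambda\ell/|T|-\ep^{-2}$. If $\partial T$ moves with outward normal velocity $h$, then
\begin{equation}\label{had}
dJ_\ep=\frac1{2\pi}\int_{\partial T}\big(|u^-|^2-|u^+|^2-\beta\big)h\,dS .
\end{equation}
If $|u^-|^2-|u^+|^2=\beta$ on $\partial T$, then the field equal to $u^-$ in $T$ and to $u^+$ in $D\setminus T$ is a steady flow.
\end{lemma}

\begin{proof}
Both energies are minima with natural boundary conditions. So Hadamard's formula gives $dE=-\frac1{2\pi}\int|u^+|^2h$ and $d\mathfrak c=\int|v|^2h$. Together with $d|T|=\int h$, this yields \eqref{had}. The two fields solve the Euler equations with pressures $-\frac12|u^+|^2$ and $\frac12(\beta-|u^-|^2)$. They are tangent to $\partial T$, so \eqref{weak} holds when the two pressures agree there.
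\end{proof}

\subsection{Basic properties}
For $X=(\xi(s),\rho(s,\theta))$ small in $C^1$, let $T(X)$ be the tube bounded by $y=\xi(s)+\ep(1+\rho(s,\theta))e_r$. We write $T_\ep=T(0)$ and $J_\ep(X)=J_\ep(T(X))$.

Fix a smooth cut-off $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Fix also $\chi_1\in C_c^\infty(\frac12,2)$ with $\chi_1(1)=1$. The diffeomorphism
\[
\Phi_X(s,y)=\big(s,\ y+\chi(r/r_0)\xi(s)+\chi_1(r/\ep)\rho(s,\theta)y\big),
\]
extended to $D$ by the identity, maps $T_\ep$ onto $T(X)$. Its $C^1$ distance from the identity is at most $C\|X\|_{C^1}$, uniformly in $\ep$.

For a metric $g'$, the energy of a $1$-form $w$ is $\int Aw\cdot w$ with $A=(g')^{-1}\sqrt{\det g'}$. Let $A_X$ be this coefficient for $\Phi_X^*g$. Let $u_X,v_X$ be the pull-backs of $u^+,v$. They minimize $\int A_Xw\cdot w$ over $D\setminus T_\ep$ and over $T_\ep$, respectively, in cohomology classes that do not depend on $X$. Here we use that the periods of a Biot--Savart field are linking numbers.

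We recall two elementary facts. First, on a fixed domain and in a fixed class, the minimum $\mathfrak m(A)$ and the minimizer $w(A)$ are smooth functions of a uniformly elliptic $A\in L^\infty$. Differentiating the Euler--Lagrange equation gives
\begin{equation}\label{soft}
|D^j\mathfrak m|\le C_j\mathfrak m,\qquad\|D^jw\|_{L^2}\le C_j\mathfrak m^{1/2},
\end{equation}
with constants that depend only on the ellipticity. Along a path of coefficients,
\begin{equation}\label{second}
\dot{\mathfrak m}=\int\dot Aw\cdot w,\qquad
\ddot{\mathfrak m}=\int\ddot Aw\cdot w-2\int A\nabla\dot\phi\cdot\nabla\dot\phi,
\end{equation}
where $\int(A\nabla\dot\phi+\dot Aw)\cdot\nabla\psi=0$ for all $\psi$.

Second, if $\phi$ has mean zero on $D\setminus T_{r_0}$, then integration along radial segments gives
\begin{equation}\label{poinc}
\|\phi\|^2_{L^2(D\setminus T_\ep)}+(\ep\lambda)^{-1}\|\phi\|^2_{L^2(\partial T_\ep)}\le C\|\nabla\phi\|^2_{L^2(D\setminus T_\ep)} .
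\end{equation}

\begin{lemma}\label{le-round}
One has $\|u_0-u_\gamma\|_{L^2(D\setminus T_\ep)}\le C\ep\lambda^{3/2}$ and $J_\ep(0)=\cW(\gamma)+O(\ep\lambda^2)$.
\end{lemma}

\begin{proof}
Write $u_0=u_\gamma+\nabla\phi$. Then $\|\nabla\phi\|^2=\int_{\partial T_\ep}\phi\,u_\gamma\cdot e_r$. By \eqref{near} and \eqref{poinc}, this is at most $C\ep\lambda^{3/2}\|\nabla\phi\|$. Lemma \ref{le-K} now gives $E(T_\ep)=L\lambda+\cK(\gamma)+O(\ep\lambda^2)$. Next, $|T_\ep|=\pi\ep^2L$. In $T_\ep$ the metric is flat up to $O(\ep)$, so $\ell(T_\ep)=L+O(\ep)$ by \eqref{soft}. Insert these values in \eqref{J}.
\end{proof}

Write $\xi=\sum\xi_ke^{iks}$ and $\rho=\sum\rho_{mk}e^{i(m\theta+ks)}$. The modes $m=\pm1$ of $\rho$ duplicate $\xi$. We therefore work in the space $\cX$ of pairs with $\rho_{\pm1,k}=0$ for all $k$. Let $G(X)$ be the gradient of $J_\ep$ on $\cX$ for the $L^2$ product $\langle\cdot,\cdot\rangle$, with measures $ds$ and $ds\,d\theta/2\pi$. We write $\|\cdot\|_n$ for the $H^n$ norm. For a smooth $X$, the notation $X=O(\ep^a)$ means $\|X\|_n\le C_n\ep^a$ for every $n$.

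For $t=(t_1,t_2)$, let $\tau_tX=(\xi(s+t_1),\rho(s+t_1,\theta+t_2))$ and $\hat J(t,X)=J_\ep(\tau_tX)$.

\begin{lemma}\label{le-log}
There is $c_0>0$ such that:
\begin{enumerate}
\item $\hat J$ is smooth on $\{|t|<1\}\times\{\|X\|_{C^1}<c_0\}$, and each of its derivatives is $O(\lambda)$.
\item For every $n$ there is $n'$ such that, if $\|X\|_{C^1}<c_0$, $\|X\|_{n'}\le1$ and $j\le2$, then
\[
\|D^jG(X)[\eta_1,\dots,\eta_j]\|_n\le C_n\lambda\prod_i\|\eta_i\|_{n'} .
\]
\end{enumerate}
If $\gamma$ depends smoothly on parameters, the same bounds hold for derivatives in the parameters.
\end{lemma}

\begin{proof}
Let $\psi_t$ shift $s$ by $t_1\chi(r/2r_0)$ and $\theta$ by $t_2\chi(r/2r_0)$. This is a diffeomorphism of $D$ that preserves $T_\ep$ and the cohomology classes. One checks that $\psi_t\Phi_{\tau_tX}\psi_t^{-1}=\Phi_{X'}$, where $X'$ is $X$ with the vector $\xi$ rotated by $t_2$. So $\hat J(t,X)$ is the functional of $T_\ep$ in the metric $\Phi_{X'}^*(\psi_t^{-1})^*g$.

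This metric is a smooth function of $(t,X)\in\R^2\times C^1$ with values in $L^\infty$, uniformly in $\ep$. Since $E=O(\lambda)$, and since $|T|$ and $\mathfrak c$ are comparable to $\ep^2$, \eqref{soft} gives (1). A change of $\gamma$ is likewise a smooth change of $g$.

For (2), differentiate the identity
\[
\langle G(X),\tau_t\eta\rangle=D_X\hat J(t,\tau_{-t}X)[\eta]
\]
in $t$ at $t=0$. This gives $|\langle G(X),\partial^\alpha\eta\rangle|\le C\lambda\|\eta\|_{C^1}\le C\lambda\|\eta\|_3$ for $|\alpha|\le n+3$, provided that $X$ is bounded in $C^{n+4}$. Hence $\|G(X)\|_n\le C\lambda$. The derivatives of $G$ are treated in the same way.
\end{proof}

Let $X=(\xi_X,\rho_X)$ and $\eta=(\xi,\rho)$. In coordinates, \eqref{had} reads
\begin{equation}\label{hadc}
DJ_\ep(X)[\eta]=\iint\mathfrak p\,\Big[\xi\cdot\Big(e_r-\frac{\partial_\theta\rho_X}{1+\rho_X}e_\theta\Big)+\ep\rho\Big]d\theta\,ds,
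\end{equation}
where $\mathfrak p$ is a positive multiple of $|u^-|^2-|u^+|^2-\beta$. Suppose that $G(X)=0$. Varying $\rho$ shows that $\mathfrak p=\mathbf a(s)\cdot e_r$ for some $\mathbf a$. Varying $\xi$ then shows that $\mathbf a=0$, because $\rho_X$ is small in $C^1$. Thus \emph{every small smooth zero of $G$ gives a steady flow}.

\section{Asymptotic behavior of $J_\ep$}

\subsection{The straight tube}
Consider first the flat metric on $(\R/L\mathbb Z)\times\R^2$. The exterior energy is infinite, but \eqref{had} and \eqref{second} remain valid for compactly supported deformations after an infinite constant is subtracted. For the tube $r<\ep$ we have $u^+=d\theta$, $u^-=\ep^{-1}\sqrt\Lambda\,ds$ and $\beta=(\Lambda-1)\ep^{-2}$. So this tube is a critical point. Its Hessian $Q(\eta)$ depends only on the normal velocity $\ep w$, where $w=\rho+\xi\cdot e_r/\ep$.

Put $\kappa=\ep|k|$. In terms of the modified Bessel functions, let
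\[
p_m(\kappa)=\frac{\kappa I_m'(\kappa)}{I_m(\kappa)},\qquad q_m(\kappa)=-\frac{\kappa K_m'(\kappa)}{K_m(\kappa)},\qquad p_m(0)=q_m(0)=|m| .
\]
The perturbation of the exterior potential is harmonic and satisfies $\ep\partial_r\phi'=\partial_\theta w$ at $r=\ep$. Thus
\begin{equation}\label{phi}
\phi'=-\sum_{m\ne0,\,k}\frac{im\,w_{mk}}{q_m(\kappa)}\,\frac{K_m(|k|r)}{K_m(\kappa)}\,e^{i(m\theta+ks)},
\end{equation}
where the last quotient means $(\ep/r)^{|m|}$ if $k=0$. In the mode $(m,k)\ne(0,0)$, the value of $|u^+|^2$ on the boundary therefore changes by $2\ep^{-2}(m^2/q_m-1)w_{mk}$. The perturbation of the interior potential has radial derivative $\sqrt\Lambda\,\partial_sw$ at $r=\ep$, so $|u^-|^2$ changes by $-2\ep^{-2}\Lambda\kappa^2w_{mk}/p_m$. For constant $w$, the functional equals $L(\frac12(1+w)^2-\ln(1+w))$ up to a constant. By \eqref{had},
\begin{equation}\label{Q}
Q(\eta)=-2L\sum_{m,k}\sigma(m,\kappa)|w_{mk}|^2,\qquad\sigma(m,\kappa)=\frac{\Lambda\kappa^2}{p_m(\kappa)}+\frac{m^2}{q_m(\kappa)}-1,
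\end{equation}
with $\sigma(0,0)=-1$.

For $m\ge0$ one has $p_m=m+\kappa I_{m+1}/I_m$ and $q_m=m+\kappa K_{m-1}/K_m$. Hence
\begin{equation}\label{bessel}
\begin{gathered}
|m|\le p_m\le|m|+\min(\kappa,\kappa^2/2),\qquad|m|\le q_m\le|m|+\kappa\quad(m\ne0),\\
q_1\le1+\kappa^2(\ln\tfrac1\kappa+C)\quad(\kappa\le1),\qquad 2\le\kappa^2/p_0\le2+\kappa .
\end{gathered}
\end{equation}
In particular,
\begin{equation}\label{sigma0}
|\sigma-\sigma_0|\le C\lambda(\kappa+\kappa^2)\quad\text{for }|m|\ne1,\qquad
\sigma_0(m,k)=\begin{cases}|m|-1,&|m|\ge2,\\2\Lambda-1,&m=0,\ k\ne0,\\-1,&m=k=0.\end{cases}
\end{equation}

Put $n_{mk}=1+|m|+\ep|k|$. On $\cX$ we use the norm $\|\eta\|_*^2=\|\xi\|_*^2+\|\rho\|_*^2$, where
\[
\|\xi\|_*^2=\sum_k\frac{1+k^2}{1+\ep|k|}|\xi_k|^2,\qquad\|\rho\|_*^2=\sum_{m,k}n_{mk}|\rho_{mk}|^2 .
\]
Fix $b\in(0,\frac12]$. We call $\eta\in\cX$ \emph{short} if $\xi_k=0$ for $|k|\le\ep^{-b}$. No condition is imposed on $\rho$.

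\begin{lemma}\label{le-coer}
There is $c>0$ such that, for small $\ep$, every short $\eta$ with $\rho_{00}=0$ satisfies $-Q(\eta)\ge c(\lambda\|\xi\|_*^2+\|\rho\|_*^2)$.
\end{lemma}

\begin{proof}
By \eqref{bessel}, $\sigma\ge\Lambda\max(2,\kappa)-1$ if $m=0$ and $k\ne0$. Also $\sigma\ge\frac{\Lambda\kappa^2+m^2}{|m|+\kappa}-1$ if $|m|\ge2$. In both cases $\sigma\ge c\,n_{mk}$.

For $m=\pm1$ we have $|w_{1,k}|^2+|w_{-1,k}|^2=|\xi_k|^2/2\ep^2$. If $\ep^{1-b}\le\kappa\le\sqrt b$, then
\[
\sigma(1,\kappa)\ge\kappa^2\big[(1-\tfrac b2)\Lambda-(1-b)\lambda-C\big]\ge\tfrac b4\lambda\kappa^2 .
\]
If $\kappa\ge\sqrt b$, then $\sigma(1,\kappa)\ge\frac{\Lambda\kappa^2}{1+\kappa}-1\ge\frac{c\lambda\kappa^2}{1+\kappa}$.
\end{proof}

\subsection{Short waves}
For short perturbations, the curved tube behaves like the straight one.

\begin{proposition}\label{pr-short}
Let $X$ be smooth with $\|X\|_{C^2}\le\ep^b$. For small $\ep$ and every short $\eta$,
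\[
|D^2J_\ep(X)[\eta,\eta]-Q(\eta)|\le\ep^{b/5}\|\eta\|_*^2 .
\]
\end{proposition}

\begin{proof}
Put $r_1=\ep^{b/2}$ and $\omega=\ep^{b/4}\lambda$. Near $\gamma$ we compute in the coordinates $(s,y)$.

\emph{Step 1: the unperturbed fields.} We claim that
\begin{equation}\label{point}
|u_X-d\theta|\le C\omega/r\quad\text{for }\ep\le r\le r_1,\qquad|v_X-ds/L|\le C\omega\quad\text{in }T_\ep .
\end{equation}
Let $f=u_X-d\theta$ on $\{\ep<r<2r_1\}$. By \eqref{near}, \eqref{soft} and Lemma \ref{le-round}, $\|f\|_{L^2}\le Cr_1\lambda$. The push-forward of $u_X$ by $\psi_{(t_1,0)}$ is the minimizer for the pushed-forward coefficient. That coefficient has a bounded $t_1$-derivative in $L^\infty$. So \eqref{soft} gives $\|\partial_sf\|_{L^2}\le C\lambda^{1/2}$, and therefore
\[
\sup_s\int|f|^2dy\le C\|f\|_{L^2}\big(\|f\|_{L^2}+\|\partial_sf\|_{L^2}\big)\le Cr_1\lambda^{3/2}.
\]
Take a point at distance $r\in[\ep,r_1]$ from the axis, and rescale the ball of radius $r/2$ about it to unit size. In this ball $rf$ is a gradient with $L^2$ norm $O(\omega)$, and $A_X-I$ is $O(r_1)$ in $C^1$. The form $d\theta+f$ solves $\dv(A_X(d\theta+f))=0$, with the conormal condition on $\partial T_\ep$. The form $d\theta$ solves the same problem with coefficient $I$. The local Schauder estimate now gives the first bound in \eqref{point}.

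In $T_\ep$, \eqref{soft} gives $\|v_X-ds/L\|_{L^2}\le C\ep^{1+b}$ and $\|\partial_sv_X\|_{L^2}\le C\ep$. The second bound follows in the same way, on balls of radius $\ep$.

\emph{Step 2: an adapted deformation.} By density, we may assume that $\eta$ is a trigonometric polynomial. Extend the boundary displacement $\xi+\ep\rho e_r$ by
\[
Y=\sum_k\chi\big(|k|\,|r-\ep|\big)\xi_ke^{iks}+\ep\sum_{m,k}\chi\big(4n_{mk}|r/\ep-1|\big)\rho_{mk}e^{i(m\theta+ks)}e_r .
\]
This field is Lipschitz and is supported in $\{r\le3\ep^b\}\subset\{r<r_1\}$. Let $\hat r=\max(r,\ep)$. We apply Parseval's identity to each of the two sums and use $\ln(1+\frac2{\ep|k|})\le\frac{C\lambda}{1+\ep|k|}$. This gives
\begin{equation}\label{Y}
\|DY/\hat r\|_{L^2}\le C\lambda^{1/2}\|\eta\|_*,\qquad\|Y/\hat r\|_{L^2}\le C\ep^b\lambda^{1/2}\|\eta\|_* .
\end{equation}
For small $t$, the map $\Phi_X+t(0,Y)$ is bi-Lipschitz and sends $T_\ep$ onto $T(X+t\eta)$. We may therefore use it to compute the Hessian by \eqref{second}.

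Let $\dot A,\ddot A$ be the $t$-derivatives of its coefficient at $t=0$. Let $\dot A^0,\ddot A^0$ be those of $\mathrm{id}+t(0,Y)$ in the flat metric. The coefficient is a smooth function of the map and of its differential. On the support of $Y$, both $g$ and $D\Phi_X$ are within $O(\omega)$ of the identity. Hence
\[
|\dot A-\dot A^0|\le C(\omega|DY|+|Y|),\qquad|\ddot A-\ddot A^0|\le C(\omega|DY|^2+|Y||DY|+|Y|^2).
\]
Put $f_1=\dot Au_X$ and $f_0=\dot A^0d\theta$. With \eqref{point} and \eqref{Y}, we obtain on the exterior domain
\begin{equation}\label{cmp}
\begin{gathered}
\Big|\int\ddot Au_X\cdot u_X-\int\ddot A^0d\theta\cdot d\theta\Big|\le C\omega\lambda\|\eta\|_*^2,\\
\|f_0\|_{L^2}\le C\lambda^{1/2}\|\eta\|_*,\qquad\|f_1-f_0\|_{L^2}\le C\omega\lambda^{1/2}\|\eta\|_* .
\end{gathered}
\end{equation}

\emph{Step 3: the perturbed potentials.} Let $\dot\phi$ be the function in \eqref{second}. Its flat counterpart is $\dot\phi_0=\phi'+Y\cdot\nabla\theta$, and $\|\nabla\dot\phi_0\|_{L^2}\le\|f_0\|_{L^2}$. For $r\ge r_1$, the function $\dot\phi_0$ is given by \eqref{phi}.

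Only modes with $|m|\ge2$ or $|k|>\ep^{-b}$ occur in \eqref{phi}. The Bessel quotient there is at most $(\ep/r)^{|m|}$, and at most $e^{-|k|(r-\ep)}$. The energy of one mode in $\{r>r_1\}$ is $2\pi Lq_m(|k|r_1)$ times its squared amplitude at $r_1$. For $|m|\ge2$ it is therefore at most $C(\ep/r_1)^3n_{mk}|\rho_{mk}|^2$. The modes $m=\pm1$ are exponentially small in $|k|r_1\ge\ep^{-b/2}$. Consequently,
\[
\|\nabla\dot\phi_0\|_{L^2(r>r_1)}+r_1^{-1}\|\dot\phi_0\|_{L^2(r_1<r<2r_1)}\le C\ep\|\eta\|_* .
\]
Put $\tilde\phi=\chi(r/r_1)\dot\phi_0$, a function on $D\setminus T_\ep$. Given $\psi$ normalized as in \eqref{poinc}, test the flat equation with $\chi(r/r_1)\psi$. By the last estimate, \eqref{poinc} and \eqref{cmp},
\[
\Big|\int(A_X\nabla\tilde\phi+f_1)\cdot\nabla\psi\Big|\le C\omega\lambda^{1/2}\|\eta\|_*\|\nabla\psi\|_{L^2}.
\]
Hence $\|\nabla(\dot\phi-\tilde\phi)\|_{L^2}\le C\omega\lambda^{1/2}\|\eta\|_*$. By \eqref{second} and \eqref{cmp}, $\ddot E$ differs from its flat value by at most $C\omega\lambda\|\eta\|_*^2$.

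Inside $T_\ep$ the same comparison applies, with no cut-off. For $j=0,1,2$, it shows that the $j$-th derivatives of $\mathfrak c/\ep^2$ and $|T|/\ep^2$ are $O(\lambda^{j/2}\|\eta\|_*^j)$. It also shows that they differ from their flat values by $O(\omega\lambda^{j/2}\|\eta\|_*^j)$. The total error in the Hessian of \eqref{J} is thus at most $C\omega\lambda^2\|\eta\|_*^2$.
\end{proof}

\subsection{Long waves}
Define the model operator on $\cX$ by
\[
\cL_0(\xi,\rho)=\Big(\cH\xi,\ -2\sum_{m,k}\sigma_0(m,k)\rho_{mk}e^{i(m\theta+ks)}\Big).
\]
From now on $a=\frac1{20}$. In the next result, $\gamma$ need not be a critical point.

\begin{proposition}\label{pr-long}
One has $G(0)=(\nabla\cW(\gamma),0)+O(\ep^{2a})$. For every $n$ there is $n'$ such that, if $X=O(\ep^{2a})$, then
\[
\|(DG(X)-\cL_0)\eta\|_n\le C_n\ep^a\|\eta\|_{n'} .
\]
\end{proposition}

\begin{proof}
We first note that, for any $\rho$, with or without the modes $\pm1$,
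\begin{equation}\label{shape}
|DJ_\ep(0)[(0,\rho)]|\le C\ep\lambda^{3/2}\|\rho\|_{C^1}.
\end{equation}
Indeed, the corresponding $\dot A$ is $O(\|\rho\|_{C^1})$ and is supported in $\{r<2\ep\}$. There the metric is flat up to $O(\ep)$. Moreover $\|u_0-d\theta\|_{L^2(\ep<r<2\ep)}\le C\ep\lambda^{3/2}$ and $\|v_0-ds/L\|_{L^2(T_\ep)}\le C\ep^2$. Since the first variation of the straight tube vanishes, \eqref{second} gives \eqref{shape}.

Next let $X=(\xi,\rho)$ be small in $H^{n_0}$, where $n_0$ is a large fixed integer. A point of $\partial T(X)$ has the form $\gamma_\xi(s)+\ep(1+\rho)e$, with a unit vector $e\perp\bt(s)$. The component of $e$ along the tangent of $\gamma_\xi$ is $O(\|\xi\|_{n_0})$, so its normal part has length $1+O(\|\xi\|_{n_0}^2)$. Therefore, in the tubular coordinates of $\gamma_\xi$, the surface is a graph $r=\ep(1+\tilde\rho)$ with
\[
\|\tilde\rho\|_{C^1}\le C\big(\|\rho\|_{n_0}+\|\xi\|_{n_0}^2+\ep\big).
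\]
Apply Lemma \ref{le-round}, estimate \eqref{shape} and Lemma \ref{le-log}(1) with $\gamma_\xi$ as the base curve. The constants involved depend on finitely many derivatives of the curve, so they are uniform. We get
\[
|J_\ep(X)-\cW(\gamma_\xi)|\le C\ep\lambda^2+C\lambda\big(\|\rho\|_{n_0}^2+\|\xi\|_{n_0}^4\big).
\]

Now take $\xi,\rho$ of norm one in $H^{n_0}$, and put $f(t,t')=J_\ep(t\xi,t'\rho)-\cW(\gamma_{t\xi})$. Then $|f|\le C\ep\lambda^2+C\lambda(t'^2+t^4)$, and the derivatives of $f$ are $O(\lambda)$. Finite differences with steps $t=\ep^{1/4}$ and $t'=\ep^{1/2}$ give
\[
|f_t|+|f_{t'}|+|f_{tt}|+|f_{tt'}|\le C\ep^{1/4}\lambda^2\qquad\text{at }(0,0).
\]
This controls $G(0)$, and also the $\xi\xi$ and $\xi\rho$ blocks of the Hessian. The $\rho\rho$ block is controlled by \eqref{sigma0} and Proposition \ref{pr-short}, with $X=0$ and $b=\frac12$. After polarization,
\[
\|G(0)-(\nabla\cW(\gamma),0)\|_{-n_0}\le C\ep^{1/5},\qquad\|(DG(0)-\cL_0)\eta\|_{-n_0}\le C\ep^{1/10}\|\eta\|_{n_0}.
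\]
By Lemma \ref{le-log}(2), the same two quantities are $O(\lambda)$ and $O(\lambda\|\eta\|_{n'})$ in every higher norm. Interpolation with a sufficiently high norm proves the claims at $X=0$. Finally, Lemma \ref{le-log}(2) gives $\|(DG(X)-DG(0))\eta\|_n\le C\lambda\ep^{2a}\|\eta\|_{n'}$.
\end{proof}

\subsection{The linearized operator}
Let $X\in\cX$ be smooth with $X=O(\ep^{2a})$. Write $\cX^n$ for the $H^n$ completion of $\cX$. Let $\hat G(t,X')=\tau_{-t}G(\tau_tX')$ be the gradient of $\hat J(t,\cdot)$. The exponents $C$ in this subsection do not depend on the constants implied in $X=O(\ep^{2a})$.

\begin{lemma}\label{le-poly}
The map $\hat G$ is smooth from $\{|t|<1\}\times\{\|X'-X\|_{7/2}<\ep^C\}$ to $\cX^{5/2}$. Each of its derivatives, including those in parameters on which $\gamma$ depends, is bounded by a power of $1/\ep$.
\end{lemma}

\begin{proof}
Extend the boundary displacement $X'-X$ linearly to an $H^4$ deformation of $D$. This transports the two Neumann problems to the fixed domains $T(X)$ and $D\setminus T(X)$. Their coefficients lie in $H^3$ and depend smoothly on $(t,X')$ and on the parameters.

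At $X'=X$ these problems are solvable in $H^4$, with bounds polynomial in $1/\ep$. To see this, dilate by $1/\ep$, so that the boundaries have bounded geometry. Then combine the local elliptic estimates with \eqref{poinc} and Poincar\'e's inequality in the tube. A Neumann series extends the bounds to the stated ball. The traces of $u^\pm$ lie in the algebra $H^{5/2}$, and \eqref{hadc} expresses $\hat G$ in terms of them.
\end{proof}

\begin{proposition}\label{pr-lin}
Let $(\gamma,Z)$ be admissible. For small $\ep$, the operator
\[
\{\eta\in\cX^{7/2}:\xi\perp Z\}\times Z\to\cX^{5/2},\qquad(\eta,z)\mapsto DG(X)\eta-(z,0),
\]
is invertible, and its inverse has norm at most $\ep^{-C}$. This is uniform over compact smooth families of admissible pairs.
\end{proposition}

\begin{proof}
Let $n'$ correspond to $n=0$ in Proposition \ref{pr-long}. Choose $b\in(0,a]$ with $bn'\le a/2$. Split $\eta=\eta^l+\eta^h$, where $\eta^l=(\xi^l,\rho_{00})$ and $\xi^l$ contains the frequencies $|k|\le\ep^{-b}$. By Proposition \ref{pr-long}, for every $\eta'$,
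\begin{equation}\label{low}
D^2J_\ep(X)[\eta^l,\eta']=\langle\cL_0\eta^l,\eta'\rangle+O(\ep^{a/2})\|\eta^l\|_*\|\eta'\|_* .
\end{equation}
By Lemma \ref{le-coer} and Proposition \ref{pr-short},
\begin{equation}\label{high}
-D^2J_\ep(X)[\eta^h,\eta^h]\ge c\big(\lambda\|\xi^h\|_*^2+\|\rho^h\|_*^2\big).
\end{equation}
The multipliers in $\cL_0$ do not mix frequencies. So, for any $\eta'$,
\begin{equation}\label{cross}
|\langle\cL_0\eta'^{\,l},\eta^h\rangle|=|\langle\mathsf R\xi'^{\,l},\xi^h\rangle|\le C\|\xi'^{\,l}\|_*\|\xi^h\|_* .
\end{equation}
Here we use $\mathsf R:H^1\to H^{-1}$ for the frequencies $|k|\le1/\ep$ of $\xi^h$, and $\mathsf R:H^2\to L^2$ for the others.

\emph{Step 1.} We claim that, for $\xi\perp Z$ and $z\in Z$,
\begin{equation}\label{infsup}
\|\eta\|_*+|z|\le C\sup_{\|\eta'\|_*=1}\big|D^2J_\ep(X)[\eta,\eta']-\langle z,\xi'\rangle\big| .
\end{equation}
If not, there is a sequence $\ep\to0$ along which the left side equals one and the supremum tends to zero. If the pair $(\gamma,Z)$ varies in a compact family, we may assume that it converges.

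Test with $\eta^h$. By \eqref{low}--\eqref{cross},
\[
c\big(\lambda\|\xi^h\|_*^2+\|\rho^h\|_*^2\big)\le o(1)+C\|\xi^h\|_* .
\]
Since $\lambda\to\infty$, this forces $\|\eta^h\|_*\to0$. Testing with $(0,1)$ then gives $\rho_{00}\to0$.

Testing with $(\xi^l,0)$ gives $\langle\cH\xi^l,\xi^l\rangle=O(1)$. By Lemma \ref{le-H}, the sum $\sum k^2\ln(2+|k|)|\xi^l_k|^2$ is therefore bounded. Along a subsequence, $\xi^l\to\bar\xi$ in $H^1$ and $z\to\bar z$, with $\bar\xi\perp Z$ and $(\bar\xi,\bar z)\ne0$. Testing with fixed trigonometric polynomials gives $\cH\bar\xi=\bar z$. This contradicts \eqref{iso} and proves \eqref{infsup}.

\emph{Step 2.} The norms $\|\cdot\|_*$ and $\|\cdot\|_{1/2}$ are equivalent up to a power of $\ep$. The Hessian is symmetric and bounded. So \eqref{infsup} shows that our operator is invertible from $H^{1/2}$ to $H^{-1/2}$, with a polynomial bound. Let $\Pi_Z$ be the $L^2$ projection on $Z$. Subtracting $\Pi_Z\xi$, we get for all $\eta\in\cX^{1/2}$
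\begin{equation}\label{apriori}
\|\eta\|_{1/2}\le\ep^{-C}\big(\|DG(X)\eta\|_{-1/2}+|\Pi_Z\xi|\big).
\end{equation}

The operator $\tau_{-t}DG(X)\tau_t$ equals $D_X\hat G(t,\tau_{-t}X)$. By Lemma \ref{le-poly}, its $t$-derivatives are polynomially bounded from $H^{7/2}$ to $H^{5/2}$. They are symmetric, so by duality and interpolation they are also polynomially bounded from $H^{1/2}$ to $H^{-1/2}$. At $t=0$ they are the iterated commutators of $DG(X)$ with $\partial_s$ and $\partial_\theta$.

Apply \eqref{apriori} to difference quotients of $\eta$ of orders one, two and three in turn, and use $|\Pi_Z\partial^\alpha\xi|\le C\|\xi\|_0$. This gives the bound in $H^{7/2}$.
\end{proof}

\subsection{Solution up to a finite-dimensional error}

\begin{proposition}\label{pr-red}
Let $(\gamma,Z)$ be admissible. For small $\ep$ there are a smooth $X_\ep=(\xi_\ep,\rho_\ep)\in\cX$ and $z_\ep\in Z$ such that
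\[
G(X_\ep)=(z_\ep,0),\qquad\xi_\ep\perp Z,\qquad\|X_\ep\|_{C^2}+|z_\ep-\nabla\cW(\gamma)|\le C\ep^{2a}.
\]
The tube $T(X_\ep)$ does not depend on the frame or on the origin of $s$. If $N=1$ and $U=0$, it does not depend on the orientation of $\gamma$ either.

If $(\gamma,Z)$ depends smoothly on a parameter $\alpha$, then on compact sets of parameters these bounds are uniform, $X_\ep$ is smooth in $\alpha$, and $\|\partial_\alpha X_\ep\|_{C^0}\to0$.
\end{proposition}

\begin{proof}
Start from $X^0=0$ and $z^0=\nabla\cW(\gamma)$. Given $(X^j,z^j)$, let $\mathsf r^j=G(X^j)-(z^j,0)$. By \eqref{iso} and $|\sigma_0|\ge1$, we can solve
\[
\cL_0\eta-(z,0)=-\mathsf r^j,\qquad\xi\perp Z,
\]
with bounds in every $H^n$ that are uniform in $\ep$. Put $X^{j+1}=X^j+\eta$ and $z^{j+1}=z^j+z$. Then
\[
\mathsf r^{j+1}=\int_0^1\big(DG(X^j+t\eta)-\cL_0\big)\eta\,dt .
\]
By Proposition \ref{pr-long} and induction, $X^j=O(\ep^{2a})$ and $\mathsf r^j=O(\ep^{(j+2)a})$.

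The exponents in Lemma \ref{le-poly} and Proposition \ref{pr-lin} do not depend on $j$. Fix $j$ large. The contraction mapping theorem then gives an exact solution $(X_\ep,z_\ep)$ within $\ep^{ja-C}$ of $(X^j,z^j)$ in $H^{7/2}\times Z$. It is unique in a ball of radius $\ep^C$, and the linearized operator is invertible at it. Note that $H^{7/2}\subset C^2$.

The functional $J_\ep$, the space $\cX$ and the operator $\cL_0$ do not depend on the choices listed in the statement. So neither do the iterates, nor, by uniqueness, the exact solution.

To see that $X_\ep$ is smooth, consider the system
\[
\hat G(t,X')-(z',0)=\tau_{-t}(z_\ep,0)-(z_\ep,0),\qquad\Pi_Z\xi'=\Pi_Z\tau_{-t}\xi_\ep .
\]
Its right sides are smooth in $t$, and $(X',z')=(\tau_{-t}X_\ep,z_\ep)$ is a continuous branch of solutions. By the implicit function theorem, $t\mapsto\tau_{-t}X_\ep$ is smooth into $H^{7/2}$. Hence $X_\ep\in C^\infty$.

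Smooth dependence on $\alpha$ also follows from the implicit function theorem. By Lemmas \ref{le-H} and \ref{le-log}, the second derivatives of $X^j$ in $\alpha$ are bounded by a power of $\lambda$. By Lemma \ref{le-poly} and Proposition \ref{pr-lin}, those of $X_\ep-X^j$ are bounded by $\ep^{-C}$, with $C$ independent of $j$. Now $X^j=O(\ep^{2a})$ and $\|X_\ep-X^j\|_{7/2}\le\ep^{ja-C}$. For $j$ large, interpolation in $\alpha$ shows that both first derivatives tend to zero.
\end{proof}

\section{Proof of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}

\subsection{Proof of Theorem \ref{thm1}}
We first construct test fields. Let $V(s)$ be a smooth vector field along $\gamma$, and let $\mathsf S(s)$ be a smooth trace-free matrix with $\mathsf S\bt=V'$. We claim that there is a divergence-free $\zeta\in C_c^\infty(D)$ with $\zeta=V$ and $\nabla\zeta=\mathsf S$ on $\gamma$.

The field $\zeta_0=V(s)+\mathsf S(s)(x-\gamma(s))$ has these values on $\gamma$, and $\dv\zeta_0=O(r)$. Let $\mathfrak j=\sqrt{\det g}$. The radial field
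\[
\zeta_1=\frac y{\mathfrak j}\int_0^1t\,(\mathfrak j\dv\zeta_0)(s,ty)\,dt
\]
is $O(r^2)$ and has the same divergence as $\zeta_0$. The divergence of $\chi(r/r_0)(\zeta_0-\zeta_1)$ has mean zero and is supported in a connected shell. We remove it with Bogovski\u\i's operator in a slightly larger shell \cite[Chapter III]{Ga}. This proves the claim.

\emph{Proof of (2).} By Fatou's lemma, $\int|u_j|^2\to\infty$. Take $V=\gamma(s)$ and $\mathsf S=\frac32\bt\otimes\bt-\frac12I$. Then $\nabla\zeta=\frac32\tilde\bt\otimes\tilde\bt-\frac12I+O(\dist(x,\gamma))$. By \eqref{conv}, the integrals $\int\dist(x,\gamma)|u_j|^2$ are bounded. So \eqref{weak} gives $\int\big(3(u_j\cdot\tilde\bt)^2-|u_j|^2\big)=O(1)$.

\emph{Proof of (1).} Let $\xi$ be a normal field with $\oint\gamma''\cdot\xi\,ds=0$ on each component. We can then choose $V=\xi+f\bt$ with $\bt\cdot V'=0$, by solving $f'=\gamma''\cdot\xi$. Take the antisymmetric matrix $\mathsf S=V'\otimes\bt-\bt\otimes V'$. The symmetric part of $\nabla\zeta$ is $O(\dist(x,\gamma))$. So \eqref{weak} and \eqref{conv} give
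\begin{equation}\label{limit}
\int_Du_\gamma\otimes u_\gamma:\nabla\zeta\,dx=0 .
\end{equation}

Move $T_\ep$ by the flow of $\zeta$, and differentiate $J_\ep$, with $M=0$, in two ways. First use \eqref{second} with $\dot A=-\nabla\zeta-(\nabla\zeta)^t$. The volume is constant. In $T_\ep$ we have $\dot A=O(\ep)$, so $\Lambda\dot\ell=O(\ep\lambda)$. Therefore
\[
\dot J_\ep=-\frac1\pi\int_{D\setminus T_\ep}u_0\otimes u_0:\nabla\zeta\,dx+O(\ep\lambda).
\]
This tends to zero by Lemma \ref{le-round} and \eqref{limit}.

Second, $\mathsf S$ is antisymmetric, so the normal velocity of $\partial T_\ep$ is $\xi\cdot e_r+\ep\rho$ with $\|\rho\|_{C^1}=O(\ep)$. By \eqref{had}, Lemma \ref{le-log}(1) and Proposition \ref{pr-long},
\[
\dot J_\ep=DJ_\ep(0)[(\xi,\rho)]\to\langle\nabla\cK(\gamma),\xi\rangle .
\]
Hence the first variation of $\cK$ vanishes whenever those of $L_1,\dots,L_N$ do. It is therefore a linear combination of them, and $\gamma$ is an equilibrium. \qed

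\subsection{Proof of Theorem \ref{thm2}}
Apply Proposition \ref{pr-red} with $Z=\{0\}$. Then $G(X_\ep)=0$. By \eqref{hadc} and Lemma \ref{le-EL}, the tube $T=T(X_\ep)$ carries a steady flow $u_\ep$. Properties (1) and (2) hold by construction. Moreover,
\[
\int_T|u_\ep|^2=\pi\Lambda\ell(T)=\pi L\lambda+O(1),
\]
since $\ell(T)=L+O(\ep^{2a})$.

It remains to prove \eqref{conv}. By \eqref{soft} and Lemma \ref{le-round}, $\|u_{X_\ep}-u_\gamma\|_{L^2(D\setminus T_\ep)}\le C\ep^a$. Also $\Phi_{X_\ep}$ is within $O(\ep^{2a})$ of the identity in $C^1$. Hence $u_\ep\to u_\gamma$ in $L^2(\{\dist(\cdot,\gamma)>\delta\})$ for every $\delta>0$. Near $\gamma$, for small $\ep$,
\[
\int_{\{\dist<\delta\}}\dist(x,\gamma)|u_\ep|^2\le C\int_{\{\ep<r<2\delta\}}(r+\ep^{2a})|u_{X_\ep}|^2+C\ep^{2a}\lambda\le C\delta+C\ep^{2a}\lambda .
\]
The same integral for $u_\gamma$ is $O(\delta)$. Let $\ep\to0$ and then $\delta\to0$. \qed

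\subsection{Proof of Theorem \ref{thm3}}
We begin with the circle in free space. For a periodic $\xi=(\xi_1,\xi_2)$, let
\[
c_\xi(\varphi)=\big((1+\xi_1)\cos\varphi,\ (1+\xi_1)\sin\varphi,\ \xi_2\big),\qquad\cW_*=\cK_0+(1-\ln8)L .
\]
The computation below is close to Thomson's analysis of the vibrations of a vortex ring \cite{Th}.

\begin{lemma}\label{le-circle}
The unit circle is a critical point of $\cW_*$, with value $-2\pi$. The kernel $Z_0$ of its Hessian consists of the normal parts of the infinitesimal rigid motions, and it has dimension five.
\end{lemma}

\begin{proof}
Put $\varrho=2\sin(\sigma/2)$ and $S_n=\sum_{i=1}^n\frac1{2i-1}$. Define one-sided finite parts by adding $f(0)\ln\delta$ to $\int_\delta^\pi f\,d\sigma/\sigma$. Then
\begin{align*}
\mathsf I_n&=\fp\!\int_0^\pi\frac{\cos n\sigma}{\varrho}\,d\sigma=\ln4-2S_{|n|},\\
\mathsf J_n&=\fp\!\int_0^\pi\frac{1-\cos n\sigma}{\varrho^3}\,d\sigma=n^2\ln2-(n^2-\tfrac14)S_n+\tfrac34n^2 .
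\end{align*}
The first formula follows from $\mathsf I_0=\ln4$ and $\mathsf I_{n-1}-\mathsf I_n=\frac2{2n-1}$. The second follows from Fej\'er's identity $(1-\cos n\sigma)/\varrho^2=\frac12\sum_{|i|<n}(n-|i|)\cos i\sigma$.

By \eqref{K0}, a circle of radius $R$ has $\cK_0=2\pi R(\ln8R-2)$. So $\cW_*=2\pi R(\ln R-1)$ on circles, and by symmetry the unit circle is critical. Again by symmetry, the Hessian is diagonal in the Fourier modes of $\xi_1$ and $\xi_2$.

Let one component of $\xi$ be $t\sqrt2\cos n\varphi$ (or $t$, if $n=0$), and let the other vanish. Let $h_n^1$ or $h_n^2$ be the coefficient of $t^2$ in $\cW_*/2\pi$. A star denotes evaluation at $\varphi+\sigma$. We insert in \eqref{K0} the identities
\begin{align*}
|c_*-c|^2&=(1+\xi_1)(1+\xi_{1*})\varrho^2+|\xi_*-\xi|^2,\\
c'\cdot c_*'&=\big[(1+\xi_1)(1+\xi_{1*})+\xi_1'\xi_{1*}'\big]\cos\sigma+\big[(1+\xi_1)\xi_{1*}'-(1+\xi_{1*})\xi_1'\big]\sin\sigma+\xi_2'\xi_{2*}' .
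\end{align*}
Averaging in $\varphi$ and using $\cos\sigma=1-\varrho^2/2$, we find
\begin{align*}
h_n^2&=n^2\mathsf I_n-\mathsf J_n+\tfrac12(\mathsf I_0-\mathsf I_n)+(1-\ln2)n^2=-(n^2-\tfrac34)S_n+\tfrac14n^2,\\
h_n^1&=(\tfrac12n^2+\tfrac18)(\mathsf I_{n+1}+\mathsf I_{n-1})-\tfrac14\mathsf I_1-\tfrac n2(\mathsf I_{n-1}-\mathsf I_{n+1})-\mathsf J_n+\tfrac12(\mathsf I_0-\mathsf I_n)+(1-\ln2)n^2+\tfrac12\\
&=-(n^2-\tfrac14)S_n+\tfrac14n^2+\tfrac12 .
\end{align*}
Thus $h_0^1=\frac12$ and $h_0^2=h_1^1=h_1^2=0$, while $h_n^1<0$ and $h_n^2<0$ for $n\ge2$. The five zero modes are the rigid motions.
\end{proof}

\emph{Step 1: an admissible family.} Since $|d(x)|\ge|x-x_0|^{-3}$, the function $\cR$ tends to $+\infty$ as $x_0\to\partial D$. Fix $\bar x\in D$ and put $C_1=\max_n\cR(\bar x,n)$. Choose a connected open set $D'\Subset D$ such that $\cR>C_1+2$ when $x_0\notin D'$.

Take $M=1-\ln(8R)$. For $x_0$ near $\overline{D'}$ and $O\in SO(3)$, formula \eqref{K0} gives
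\[
\cW(x_0+ROc_\xi)=R\,\cW_*(c_\xi)+\cK_1(x_0+ROc_\xi).
\]
Because $\oint c_\xi'\,d\varphi=0$, Taylor's formula shows that $R^{-2}B_\gamma$, restricted to $\R^3\setminus D$, is smooth in $(R,x_0,O,\xi)$ up to $R=0$. At $R=0$ and $\xi=0$ it equals $\frac\pi2d$, with $n=O(0,0,1)^t$. By \eqref{K1},
\[
\cK_1=R^4\,\mathcal V(R,x_0,O,\xi),\qquad\mathcal V(0,x_0,O,0)=-\frac\pi8\cR(x_0,n),
\]
where $\mathcal V$ is a double line integral with a kernel that is smooth up to $R=0$.

Apply the implicit function theorem, using Lemmas \ref{le-H} and \ref{le-circle}. For small $R$ there is a unique small $\xi=\xi(R,x_0,O)\perp Z_0$ at which the gradient of $\cW_*+R^3\mathcal V$ lies in $Z_0$. It is $R^3$ times a smooth function of the parameters. By uniqueness, composing $O$ with a symmetry of the circle only reparametrizes the curve. In particular, a shift in $\varphi$ is a change of $O$, so $\xi$ is smooth in $\varphi$. We obtain a smooth family of unoriented curves $\gamma_\alpha$, where $\alpha=(x_0,\pm n)$, with
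\begin{equation}\label{Wred}
\cW(\gamma_\alpha)=-2\pi R-\frac\pi8R^4\big(\cR(\alpha)+O(R)\big).
\end{equation}

Up to a tangential field, a normal variation of $\gamma_\alpha$ is a variation of $\xi$. After scaling by $1/R$, the two are related by a smooth matrix that is $O(R^3)$-close to the identity. Let $Z_\alpha$ be the image of $Z_0$ under the adjoint of this correspondence. Then $\nabla\cW(\gamma_\alpha)\in Z_\alpha$.

After scaling, the space $Z_\alpha$, the Hessian at $\gamma_\alpha$ and the fields $\partial_\alpha\gamma_\alpha$ are $O(R^3)$-close to those of the circle. Hence, for small $R$, the pair $(\gamma_\alpha,Z_\alpha)$ is admissible, and
\begin{equation}\label{pairing}
\text{the $L^2$ pairing of the normal parts of the fields $\partial_\alpha\gamma_\alpha$ with $Z_\alpha$ is nondegenerate.}
\end{equation}
We now fix such an $R$.

\emph{Step 2: the reduced function.} Let $T_\alpha$ and $z_\ep(\alpha)$ be given by Proposition \ref{pr-red}. The function $j_\ep(\alpha)=J_\ep(T_\alpha)$ is smooth on $\mathcal A=D'\times\R P^2$. By Lemmas \ref{le-round} and \ref{le-log}, it converges uniformly to $\cW(\gamma_\alpha)$.

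Vary $\alpha$, and let $\dot\gamma$ be the normal velocity of $\gamma_\alpha$. Since $X_\ep\to0$ in $C^1$ and $\partial_\alpha X_\ep\to0$ in $C^0$, the normal velocity of $\partial T_\alpha$ is $\dot\gamma\cdot e_r+o(1)$. The same normal velocity is produced, at fixed $\alpha$, by some $\eta=(\xi,\rho)\in\cX$. To find $\eta$, solve for the bracket in \eqref{hadc}; the Fourier modes $m=\pm1$ show that $\xi=\dot\gamma+o(1)$. Therefore
\[
dj_\ep=\langle G(X_\ep),\eta\rangle=\langle z_\ep(\alpha),\ \dot\gamma+o(1)\rangle .
\]
By \eqref{pairing}, $z_\ep(\alpha)=0$ at every critical point of $j_\ep$ when $\ep$ is small. So every critical point gives a steady flow. It satisfies (1)--(3) of Theorem \ref{thm2} with respect to $\gamma_\alpha$, by the proof in Section 4.2, which is uniform in $\alpha$.

\emph{Step 3: three critical points.} Put $f_\ep=-8(j_\ep+2\pi R)/(\pi R^4)$. By \eqref{Wred}, $|f_\ep-\cR|<\frac12$ when $R$, and then $\ep$, are small. So the set $\{f_\ep\le C_1+1\}$ is compact in $\mathcal A$. It contains $\{\bar x\}\times\R P^2$, which has category three in $\mathcal A$.

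By the Lusternik--Schnirelmann theorem \cite[Section II.5]{St}, the numbers
\[
c_i=\inf\Big\{\max_Sf_\ep:\ S\text{ compact},\ \operatorname{cat}_{\mathcal A}S\ge i\Big\},\qquad i=1,2,3,
\]
are critical values. If two of them coincide, the critical set at that level has category at least two.

If the three values are distinct, the tubes are distinct, because $J_\ep$ takes different values on them. Otherwise there are infinitely many tubes. Indeed, suppose that there were only finitely many. The critical set would then be a finite disjoint union of compact sets on each of which $T_\alpha$ is constant. Each of these sets has diameter $O(R^3)$, because $T_\alpha$ is within $O(R^4)$ of the circle with parameters $\alpha$. Such a union has category one, a contradiction. This proves (1).

Along a subsequence, the critical points $\alpha_\ep$ converge to some $\alpha$. Since $z_\ep(\alpha_\ep)=0$, Proposition \ref{pr-red} gives $\nabla\cW(\gamma_\alpha)=0$. Moreover $u_\ep-u_{\gamma_{\alpha_\ep}}\to0$ and $u_{\gamma_{\alpha_\ep}}\to u_{\gamma_\alpha}$ in $L^1(D)$. This proves (2).

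Finally, $c_1=\min f_\ep$, and $f_\ep\to\cR$ uniformly as $\ep\to0$ and then $R\to0$. This proves (3). \qed

\end{document}
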